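\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}

\begin{document}
\title{Braid groups are conjugacy separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Artin braid group $B_n$ is conjugacy separable for every $n$, and that so is every subgroup of finite index in the pure braid group $P_n$. We obtain the same conclusion for the Artin groups of types $B$, $\widetilde A$ and $\widetilde C$.
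\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is conjugacy separable if any two elements that are not conjugate in $G$ remain non-conjugate in some finite quotient of $G$. It is hereditarily conjugacy separable if all of its subgroups of finite index have this property. Right-angled Artin groups are hereditarily conjugacy separable \cite{Min12}, and so are the fundamental groups of compact orientable $3$-manifolds \cite{HWZ13}, among them the braid group $B_3$. In this paper, we prove that the pure braid group $P_n$ is hereditarily conjugacy separable for all $n$ (Theorem~\ref{thm:pure}), and we deduce that the braid group $B_n$ is conjugacy separable for all $n$ (Theorem~\ref{thm:full}). Thus the finite quotients of $B_n$ classify closed braids in the solid torus. We know of no earlier proof of either statement for general $n$.

The usual general criteria do not apply to these groups. Finitely presented residually free groups are conjugacy separable, by Chagas and Zalesskii \cite{CZ09}, but Cohen, Falk, and Randell \cite{CFR11} showed that $P_n$ is not residually free for $n\ge 4$. Virtual retracts of right-angled Artin groups are conjugacy separable \cite{Min12}, but pure braid groups are in general not virtually special, see Wu and Ye \cite{WY26}. Nor is it enough that $P_n$ is an iterated semidirect product of free groups, since such a product can have unsolvable conjugacy problem \cite{Mil71}.

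The obstruction found in \cite{CFR11} is a Brunnian braid, one which becomes trivial when any strand is deleted. Such braids also defeat the obvious induction on the number of strands. Our remedy is to add strands before deleting any. A pseudo-Anosov braid has many periodic orbits, and each of them supplies a new strand for a power of the braid. Finite quotients recognize these strands, by a Lefschetz number count. If three of them are chosen with generic linking numbers, then the original strands can be deleted one at a time, and every braid met along the way is pseudo-Anosov. Each deletion then poses a conjugacy problem in the group of a $3$-manifold, where the theorem of Hamilton, Wilton, and Zalesskii \cite{HWZ13} applies. Reducible braids are handled by carrying out this procedure inside an innermost reducing curve.

The closest earlier work known to us is that of Liu \cite{Liu23a}, who proved that the actions of a mapping class on the finite quotients of the surface group determine its conjugacy class up to finitely many possibilities. The idea of recognizing periodic orbits in finite quotients by means of Lefschetz numbers and conjugacy separability is his \cite{Liu23a,Liu23b}, and Proposition~\ref{prop:down} is a version of it. Our supply of orbits comes from Fried's theory of homology directions \cite{Fri82}. Deleting a strand is a Dehn filling of the mapping torus, and Dehn filling has been used to study profinite rigidity of $3$-manifolds by Xu \cite{Xu}. No profinite rigidity theorem is used below.

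\section{Conjugacy in profinite completions}

All groups in this section are residually finite. We regard such a group $G$ as a subgroup of its profinite completion $\hat G$, and write $\bar X$ for the closure in $\hat G$ of a subset $X$. The group $G$ is conjugacy separable if and only if elements of $G$ that are conjugate in $\hat G$ are conjugate in $G$.

Let $C(g)=C_G(g)$ be the centralizer of $g$ in $G$. Call $g$ \emph{tame} if
\[
c\in\hat G\ \text{ and }\ cgc^{-1}\in G\qquad\Longrightarrow\qquad c\in G\cdot\bar{C(g)}.
\]
Equivalently, for each $h\in G$, the elements of $G$ conjugating $g$ to $h$ are dense among the elements of $\hat G$ that do so. Central elements are tame, and automorphisms of $G$ preserve tameness. The first part of the next lemma is a form of Minasyan's centralizer criterion \cite{Min12}.

\begin{lemma}\label{lem:tame}
Let $G$ be a residually finite group.
\begin{enumerate}
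\item\label{item:hcs} $G$ is hereditarily conjugacy separable if and only if all of its elements are tame.
\item\label{item:power} If $g^k$ is tame and $C(g^k)=C(g)$, then $g$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that all elements are tame. Let $H$ have finite index in $G$, and let $g,h\in H$ be conjugate by $c\in\hat H=\bar H$. Since $\bar H$ is open in $\hat G$, it contains an element of $G$ conjugating $g$ to $h$. This element lies in $\bar H\cap G=H$.

Conversely, suppose that $G$ is hereditarily conjugacy separable and that $cgc^{-1}=h\in G$. Given a normal subgroup $N$ of finite index, write $c=\gamma\nu$ with $\gamma\in G$ and $\nu\in\bar N$. The element $\gamma^{-1}h\gamma=\nu g\nu^{-1}$ lies in $H=N\langle g\rangle$ and is conjugate to $g$ in $\hat H$. So it is conjugate to $g$ by an element of $H$, and hence by an element $\nu_0\in N$. Then $\gamma\nu_0\in G$ conjugates $g$ to $h$, and agrees with $c$ modulo $\bar N$. As $N$ is arbitrary, $g$ is tame.

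For part \eqref{item:power}, if $cgc^{-1}\in G$ then $cg^kc^{-1}\in G$, so $c\in G\cdot\bar{C(g^k)}=G\cdot\bar{C(g)}$.
\end{proof}

The group $P_n$ is residually torsion-free nilpotent \cite{FR88}, so roots in $P_n$ are unique. Hence $C(g^k)=C(g)$ for all $g\in P_n$ and $k\ge1$, and \emph{a pure braid with a tame positive power is tame}. Tameness and centralizers of pure braids always refer to the pure braid group.

Our main external tool is the following theorem, whose proof depends on work of Agol and Wise.

\begin{theorem}[Hamilton, Wilton, and Zalesskii \cite{HWZ13}]\label{thm:HWZ}
The fundamental group of a compact orientable $3$-manifold is conjugacy separable.
\end{theorem}

This applies to finite covers as well, so every element of such a group is tame.

\section{Deleting and adding a strand}

We view $B_n$ as the mapping class group of a closed disk with $n$ marked points, see \cite{Bir75,FM12}. Deleting a strand gives a split exact sequence
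\begin{equation}\label{eq:FN}
1\longrightarrow F\longrightarrow P_{n+1}\xrightarrow{\ p\ }P_n\longrightarrow 1.
\end{equation}
Here $F=F_n$ is the fundamental group of the compact surface $\Sigma$ obtained from the disk by removing small open disks about the $n$ marked points. Since $F$ is finitely generated and \eqref{eq:FN} splits, the profinite completions form a split exact sequence too, and $\hat F\cap P_{n+1}=F$.

An \emph{extension} of $g\in P_n$ is an element $\tilde g\in P_{n+1}$ with $p(\tilde g)=g$. Conjugation by $\tilde g$ is an automorphism of $F$, whose outer class is induced by the mapping class $g$. Write $C_F(\tilde g)=C(\tilde g)\cap F$.

\begin{lemma}\label{lem:fiber}
If $\tilde g\in P_{n+1}$, $u\in\hat F$, and $u\tilde gu^{-1}\in P_{n+1}$, then $u\in F\cdot\bar{C_F(\tilde g)}$.
\end{lemma}

\begin{proof}
Let $\Pi=F\rtimes\langle t\rangle$, where $t$ has infinite order and acts on $F$ as $\tilde g$ does. This is the fundamental group of the mapping torus of a homeomorphism of $\Sigma$, and $\hat\Pi=\hat F\rtimes\hat\Z$. We have $u\tilde gu^{-1}=v\tilde g$ with $v\in F$, so $utu^{-1}=vt\in\Pi$. By Theorem~\ref{thm:HWZ}, $t$ is tame in $\Pi$. Its centralizer is $C_F(\tilde g)\times\langle t\rangle$. Therefore $u=u_0\,z\,t^{\tau}$ with $u_0\in F$, $z\in\bar{C_F(\tilde g)}$, and $\tau\in\hat\Z$. Projecting to $\hat\Z$ shows that $\tau=0$.
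\end{proof}

Our first proposition passes tameness from a braid to an extension of it.

\begin{proposition}\label{prop:up}
Let $\tilde g$ be an extension of $g$. If $g$ is tame and $p(C(\tilde g))$ has finite index in $C(g)$, then $\tilde g$ is tame.
\end{proposition}

\begin{proof}
Let $c\in\hat P_{n+1}$ satisfy $c\tilde gc^{-1}\in P_{n+1}$. Since $g$ is tame, $p(c)\in P_n\cdot\bar{C(g)}$. By the finite index hypothesis and compactness, $\bar{C(g)}$ is a union of finitely many left cosets of $p\bigl(\bar{C(\tilde g)}\bigr)$, each represented by an element of $P_n$. Hence
\[
c=\gamma uz,\qquad \gamma\in P_{n+1},\quad u\in\hat F,\quad z\in\bar{C(\tilde g)}.
\]
Now $u\tilde gu^{-1}=\gamma^{-1}(c\tilde gc^{-1})\gamma$ lies in $P_{n+1}$. By Lemma~\ref{lem:fiber}, $u\in F\cdot\bar{C_F(\tilde g)}$, and so $c\in P_{n+1}\cdot\bar{C(\tilde g)}$.
\end{proof}

\begin{remark}
The hypothesis on centralizers says that the conjugacy class of $\tilde g$ under $F$ has a finite orbit under $C(g)$. It fails for the Brunnian braid $[[A_{1,2},A_{2,3}],[A_{2,3},A_{3,4}]]\in P_4$ of \cite{CFR11}, whichever strand is deleted. Indeed, in that case $g=1$, and $\tilde g\in F$ is a non-peripheral loop, which has an infinite orbit under $P_3$.
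\end{remark}

To pass tameness in the other direction we use Nielsen fixed point theory, for which we refer to Jiang \cite{Jia83}. Assume that $n\ge2$, so that $F$ has trivial center, and let $f\colon\Sigma\to\Sigma$ represent $g\in P_n$. The extensions of $g$ correspond bijectively to the automorphisms of $F$ in the outer class of $f$, and so to the lifts of $f$ to the universal cover of $\Sigma$. Thus the $F$-conjugacy classes of extensions of $g$ are the \emph{fixed point classes} of $f$, possibly empty. If $x$ is an interior fixed point of $f$, then marking $x$ produces an extension which represents the class of $x$. Each class $R$ has an index $\ind(R)\in\Z$, which depends only on $g$ and $R$, and only finitely many classes have nonzero index. These classes, and the extensions belonging to them, are called \emph{essential}.

Let $N$ be a characteristic subgroup of finite index in $F$. The group $\hat P_{n+1}$ acts by conjugation on the abelianization $H_1(N;\Z)\otimes\hat\Z$ of $\bar N=\hat N$. For $y\in\hat P_{n+1}$, set
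\[
L_N(y)=1-\tr\bigl(y\mid H_1(N;\Z)\otimes\hat\Z\bigr)\in\hat\Z .
\]
This is a class function on $\hat P_{n+1}$, and it is constant on cosets of $\bar N$. If $\tilde g$ is an extension of $g$, then
\begin{equation}\label{eq:lefschetz}
L_N(\tilde g)=|C_{F/N}(\tilde g)|\,\sum_R\ind(R),
\end{equation}
where $C_{F/N}(\tilde g)$ is the subgroup of $F/N$ fixed by $\tilde g$, and $R$ runs over the fixed point classes of $g$ that meet the coset $N\tilde g$.

To see this, deform $f$ to a map with isolated fixed points. The extension $\tilde g$ determines a lift $f_N$ of $f$ to the finite cover of $\Sigma$ with group $N$, and $L_N(\tilde g)$ is the Lefschetz number of $f_N$. Let $x$ be a fixed point of $f$, with class represented by the extension $\tilde g_x$. The fixed points of $f_N$ over $x$ correspond to the elements $b\in F/N$ with $b\tilde g_xb^{-1}\equiv\tilde g$ modulo $N$. There are either none or $|C_{F/N}(\tilde g)|$ of these, and each has the same local index as $x$. The Lefschetz--Hopf formula now gives \eqref{eq:lefschetz}.

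\begin{proposition}\label{prop:down}
Let $n\ge2$ and $g\in P_n$. If some essential extension of $g$ is tame, then $g$ is tame.
\end{proposition}

\begin{proof}
Let $\tilde g$ be a tame essential extension, and suppose that $cgc^{-1}=h\in P_n$ with $c\in\hat P_n$. Choose $\tilde c\in\hat P_{n+1}$ over $c$, and put $y=\tilde c\tilde g\tilde c^{-1}$, so that $p(y)=h$. We claim that $y$ is conjugate under $\hat F$ to an element of $P_{n+1}$.

Let $N_1\supset N_2\supset\cdots$ be a cofinal sequence of characteristic subgroups of finite index in $F$. By Lemma~\ref{lem:fiber}, extensions of $g$ in different fixed point classes are not conjugate under $\hat F$. By compactness, for large $i$ no essential class of $g$ other than that of $\tilde g$ meets $N_i\tilde g$. So \eqref{eq:lefschetz} gives
\[
L_{N_i}(y)=L_{N_i}(\tilde g)\ne0\qquad\text{for all large $i$.}
\]
The coset $\bar{N_i}\,y$ contains an extension of $h$. Applying \eqref{eq:lefschetz} to this extension, we find that some essential class of $h$ meets $\bar{N_i}\,y$. Since $h$ has only finitely many essential classes, a single one of them, represented by $\tilde h$ say, meets $\bar{N_i}\,y$ for every $i$. The sets
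\[
\{w\in\hat F\mid wyw^{-1}\in\bar{N_i}\,\tilde h\}
\]
are therefore closed, nonempty, and nested. An element $w$ of their intersection satisfies $wyw^{-1}=\tilde h$, which proves the claim.

Since $w\tilde c$ conjugates the tame element $\tilde g$ into $P_{n+1}$, it lies in $P_{n+1}\cdot\bar{C(\tilde g)}$. Applying $p$ gives $c\in P_n\cdot\bar{C(g)}$.
\end{proof}

\section{Cables and periodic orbits}

We recall the Nielsen--Thurston classification for pure braids, see \cite{BLM83,FM12,GW04}. A pure braid $g$ has a canonical reduction system $\sigma(g)$, a set of disjoint essential simple closed curves, taken up to isotopy. It satisfies $\sigma(hgh^{-1})=h\sigma(g)$ and $\sigma(g^k)=\sigma(g)$ for $k\ge1$. The braid $g$ preserves each piece of the marked disk cut along $\sigma(g)$, and on each piece it is either the identity or pseudo-Anosov, up to twisting along the boundary. Among the systems of curves with this property, $\sigma(g)$ is the one in which every curve either borders a pseudo-Anosov piece or carries a nonzero twist. An essential curve which is fixed by $g$ but is not in $\sigma(g)$ lies in an identity piece. If $\sigma(g)$ is empty, then $g$ is pseudo-Anosov or central. The center of $P_m$ is generated by the full twist $\Delta_m^2$. If $\beta\in P_m$ is pseudo-Anosov, then $\langle\beta,\Delta_m^2\rangle$ has finite index in $C(\beta)$.

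For $\ell,m\ge1$, let
\[
\kappa\colon P_\ell\times P_m\longrightarrow P_{\ell+m-1}
\]
be the cabling homomorphism. The braid $\kappa(\alpha,\beta)$ is obtained by replacing the last strand of $\alpha$ by a tube containing $\beta$. We have $\kappa(\alpha,\beta)=\alpha$ if $m=1$, and $\kappa(\alpha,\beta)=\beta$ if $\ell=1$. The map $\kappa$ is injective and commutes with deleting strands of $\beta$. If $\ell,m\ge2$, its image is the stabilizer of the curve $\delta$ surrounding the last $m$ marked points.

For $m\ge2$, say that the tube of $g=\kappa(\alpha,\beta)$ is \emph{canonical} if $\ell=1$ or $\delta\in\sigma(g)$. This is always the case when $\beta$ is pseudo-Anosov. Distinct curves of $\sigma(g)$ enclose distinct sets of marked points, so a pure braid commuting with $g$ fixes each of them. Consequently,
\begin{equation}\label{eq:centralizer}
C(\kappa(\alpha,\beta))=\kappa\bigl(C(\alpha)\times C(\beta)\bigr)\qquad\text{if the tube is canonical.}
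\end{equation}

\begin{lemma}\label{lem:cable}
Let $\alpha\in P_\ell$ and $\beta\in P_m$ with $m\ge2$, and let $\beta'$ be obtained from $\beta$ by deleting a strand. Suppose that $\kappa(\alpha,\beta')$ is tame. Then $\kappa(\alpha,\beta)$ is tame in each of the following cases.
\begin{enumerate}
\item\label{item:two} $m=2$.
\item\label{item:three} $m=3$ and the tube of $\kappa(\alpha,\beta')$ is canonical.
\item\label{item:central} $m\ge3$, $\beta$ is central, and the tube of $\kappa(\alpha,\beta')$ is canonical.
\item\label{item:pA} $\beta'$ is pseudo-Anosov.
\end{enumerate}
\end{lemma}

\begin{proof}
In every case $C(\kappa(\alpha,\beta'))=\kappa(C(\alpha)\times C(\beta'))$. This is trivial in case \eqref{item:two}, and follows from \eqref{eq:centralizer} in the other cases. The centralizer of $\kappa(\alpha,\beta)$ contains $\kappa(C(\alpha)\times C(\beta))$. So by Proposition~\ref{prop:up}, it is enough to check that the image of $C(\beta)$ has finite index in $C(\beta')$. This image contains $\beta'$ and $\Delta_{m-1}^2$, which settles cases \eqref{item:two}, \eqref{item:three}, and \eqref{item:pA}. In case \eqref{item:central}, the image is all of $P_{m-1}$.
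\end{proof}

\begin{lemma}\label{lem:slope}
For each $\alpha\in P_\ell$ there is a number $\rho\in\Q$ such that the tube of $\kappa(\alpha^k,\Delta_2^{2j})$ is canonical whenever $k\ge1$ and $j/k\ne\rho$.
\end{lemma}

\begin{proof}
Suppose that the tube of $u=\kappa(\alpha^{k_0},\Delta_2^{2j_0})$ is not canonical, where $k_0\ge1$. If there is no such $u$, any $\rho$ will do. The curve $\delta$ lies in an identity piece of $u$, and the Dehn twist about $\delta$ is $T=\kappa(1,\Delta_2^2)$. Hence $\delta\in\sigma(u^kT^i)$ for all $k\ge1$ and $i\ne0$. Since
\[
\kappa(\alpha^k,\Delta_2^{2j})^{k_0}=u^k\,T^{jk_0-j_0k},
\]
we may take $\rho=j_0/k_0$.
\end{proof}

Write $\lk_\beta(i,j)$ for the linking number of the strands $i$ and $j$ of a pure braid $\beta$. It is additive in $\beta$, and is not affected by deleting other strands. The next lemma is a consequence of Fried's theory \cite{Fri82}. We include a proof.

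\begin{lemma}\label{lem:orbit}
Let $\beta\in P_m$ be pseudo-Anosov, and let $Z\subset\Q^m$ be a finite union of proper affine subspaces. There are an integer $k\ge1$ and an extension $\tilde\beta\in P_{m+1}$ of $\beta^k$ with the following properties.
\begin{enumerate}
\item\label{item:stillpA} $\tilde\beta$ is pseudo-Anosov.
\item\label{item:essential} For all $\ell$ and all $\alpha\in P_\ell$, the braid $\kappa(\alpha^k,\tilde\beta)$ is an essential extension of $\kappa(\alpha,\beta)^k$.
\item\label{item:generic} $\frac1k\bigl(\lk_{\tilde\beta}(1,m+1),\dots,\lk_{\tilde\beta}(m,m+1)\bigr)\notin Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Collapse the boundary of the disk to an additional marked point, and let $f$ be the pseudo-Anosov homeomorphism of the resulting sphere that corresponds to $\beta$. Let $S$ be the complement of the marked points, and let $M$ be the mapping torus of $f|_S$. Then $\pi_1(M)=p^{-1}(\langle\beta\rangle)\subset P_{m+1}$ and $H_1(M;\Z)=\Z^m\oplus\Z$. An extension of $\beta^k$ has homology class $(v,k)$, where $v$ lists the linking numbers of the new strand.

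Choose a Markov partition for $f$, with the marked points and singularities on the sides of the rectangles \cite{FLP}. Its transition graph $\G$ is strongly connected. The interiors of the rectangles are simply connected subsets of $S$, so there is a natural map $\G\to M$, well defined up to homotopy.

We claim that $H_1(\G;\Q)\to H_1(M;\Q)$ is onto. If not, some nonzero class $a\in H^1(M;\Z)$ vanishes on $\G$. Directed cycles have positive last coordinate, so $a$ is not a multiple of that coordinate. Hence $a$ restricts to a nonzero class on $S$. It defines a nontrivial $\Z$-cover $\widetilde S\to S$, together with a lift $\tilde f$ of $f$. Since $a$ vanishes on $\G$, the sheets over the interior of each rectangle can be numbered by integers, compatibly with the deck group, so that $\tilde f$ preserves the numbering. Let $E\subset S$ be the set of points over which this numbering does not extend to a locally constant function. The set $E$ is invariant under $f$, and is a finite union of points and of arcs in the sides of the rectangles. If $E$ were finite, the cover would be trivial. So $E$ contains a stable or an unstable arc. Iterating $f^{-1}$ or $f$, we obtain arbitrarily long segments of leaves contained in the sides of the rectangles. This is impossible, and the claim follows.

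Since $\G$ is strongly connected, the directed cycles based at a given vertex span $H_1(\G;\Q)$. Their classes in $H_1(M;\Z)$ therefore form a semigroup which spans $H_1(M;\Q)$. Such a semigroup contains all positive integer combinations of a basis, so it is not contained in a finite union of proper linear subspaces.

A directed cycle of length $k$ determines a point $x$ with $f^k(x)=x$. The sides of the rectangles contain only finitely many periodic points, and each point has finitely many itineraries. So if the class of the cycle lies off a certain finite union of lines, the orbit of $x$ stays in the interiors of the rectangles. In that case $x$ is nonsingular and unmarked, and its trajectory in $M$ is freely homotopic to the cycle. By the previous paragraph, we can choose such a cycle whose class $(v,k)$ also satisfies $v/k\notin Z$.

Let $\tilde\beta$ be the extension of $\beta^k$ obtained by marking $x$. Then \eqref{item:generic} holds, and so does \eqref{item:stillpA}, because $f^k$ remains pseudo-Anosov when $x$ is marked. Finally, $x$ is an interior fixed point in a pseudo-Anosov piece of the standard representative of $\kappa(\alpha,\beta)^k$. By Jiang and Guo \cite{JG93}, such a point forms a fixed point class by itself, and has nonzero index. Marking it yields $\kappa(\alpha^k,\tilde\beta)$, which proves \eqref{item:essential}.
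\end{proof}

We can now carry out the exchange of strands described in the Introduction.

\begin{proposition}\label{prop:exchange}
Suppose that every element of $P_\ell$ is tame. If $\alpha\in P_\ell$, and $\beta\in P_m$ is pseudo-Anosov, then $\kappa(\alpha,\beta)$ is tame.
\end{proposition}

\begin{proof}
Put $\beta_0=\beta$ and apply Lemma~\ref{lem:orbit} three times. For $i=1,2,3$, we obtain a pseudo-Anosov extension $\beta_i\in P_{m+i}$ of a power $\beta_{i-1}^{k_i}$. Let $K_0=1$ and $K_i=k_1\cdots k_i$, and set
\[
g_i=\kappa(\alpha^{K_i},\beta_i).
\]
Then $g_0=\kappa(\alpha,\beta)$, and $g_i$ is an essential extension of $g_{i-1}^{k_i}$.

Call $\lk_{\beta_i}(r,s)/K_i$ the normalized linking number of the strands $r$ and $s$. Once defined, it does not change at later steps. By Lemma~\ref{lem:orbit}\eqref{item:generic}, we can arrange at each step that the normalized linking numbers involving the new strand are different from one another, from all earlier ones, and from the number $\rho$ associated to $\alpha$ by Lemma~\ref{lem:slope}.

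Let $Q=\{m+1,m+2,m+3\}$ be the set of new strands. For a nonempty subset $I$ of $\{1,\dots,m+3\}$, let $\beta_I$ be the braid formed by the strands of $\beta_3$ indexed by $I$. We claim that $\beta_I$ is pseudo-Anosov whenever $Q\subseteq I$. It is not central, since its linking numbers are not all equal. Suppose that it fixes an essential curve, enclosing the set $J\subsetneq I$ with $|J|\ge2$. Then
\[
\lk(r,s)=\lk(r,s')\qquad\text{for all $r\in I\smallsetminus J$ and $s,s'\in J$.}
\]
If $Q\not\subseteq J$, taking $r\in Q\smallsetminus J$ contradicts our choices. If $Q\subseteq J$, so does taking $s=m+1$ and $s'=m+2$. This proves the claim.

Now set $g_I=\kappa(\alpha^{K_3},\beta_I)$, and enlarge $I$ one strand at a time. The braid $g_{\{m+1\}}=\alpha^{K_3}$ is tame by hypothesis. So $g_{\{m+1,m+2\}}$ is tame, by Lemma~\ref{lem:cable}\eqref{item:two}. The tube of this braid is canonical by Lemma~\ref{lem:slope}, because the normalized linking number of its two inner strands is not $\rho$. So $g_Q$ is tame, by Lemma~\ref{lem:cable}\eqref{item:three}. By the claim, Lemma~\ref{lem:cable}\eqref{item:pA} applies each time one of the strands $1,\dots,m$ is restored. We conclude that $g_3$ is tame.

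If $g_i$ is tame and $i\ge1$, then $g_{i-1}^{k_i}$ is tame by Proposition~\ref{prop:down}, and hence so is $g_{i-1}$. Thus $g_0$ is tame.
\end{proof}

\section{Braid groups are conjugacy separable}

\begin{theorem}\label{thm:pure}
For every $n$, the pure braid group $P_n$ is hereditarily conjugacy separable.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:tame}, we must show that each $g\in P_n$ is tame. We use induction on $n$. Central elements are tame, and this covers the case $n\le2$. If $g$ is pseudo-Anosov, apply Proposition~\ref{prop:exchange} with $\ell=1$.

Otherwise $\sigma(g)$ is nonempty. Conjugating by an element of $B_n$, we may assume that an innermost curve of $\sigma(g)$ is the curve $\delta$ surrounding the last $m$ marked points, where $2\le m<n$. Then $g=\kappa(\alpha,\beta)$, where $\alpha\in P_\ell$ with $\ell=n-m+1<n$, and $\beta\in P_m$ is either pseudo-Anosov or central. In the first case, $g$ is tame by the inductive hypothesis and Proposition~\ref{prop:exchange}.

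Suppose that $\beta$ is central. Delete one of its strands to obtain $\beta'$. The braid $\kappa(\alpha,\beta')\in P_{n-1}$ is tame by induction. If $m=2$, then $g$ is tame by Lemma~\ref{lem:cable}\eqref{item:two}. If $m\ge3$, we have only forgotten a marked point in an identity piece, and that piece still contains at least two marked points. The other pieces, and the twists along the curves of $\sigma(g)$, are unchanged. So the tube of $\kappa(\alpha,\beta')$ is canonical, and $g$ is tame by Lemma~\ref{lem:cable}\eqref{item:central}.
\end{proof}

Say that roots in a group $G$ are unique up to conjugacy if $g^k=h^k$, with $k\ge1$, implies that $g$ and $h$ are conjugate in $G$. Gonz\'alez-Meneses \cite{Gon03} proved that $B_n$ has this property.

\begin{theorem}\label{thm:full}
For every $n$, the braid group $B_n$ is conjugacy separable. More generally, so is any subgroup $G$ of finite index in $B_n$ in which roots are unique up to conjugacy.
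\end{theorem}

\begin{proof}
The subgroup $H=G\cap P_n$ is normal in $G$, of finite index $k$ say, and is conjugacy separable by Theorem~\ref{thm:pure}. Suppose that $g,h\in G$ are conjugate in $\hat G=G\cdot\hat H$. After replacing $h$ by a conjugate in $G$, they are conjugate by an element of $\hat H$. The same is then true of $g^k$ and $h^k$, which lie in $H$. Hence $h^k=(\gamma g\gamma^{-1})^k$ for some $\gamma\in H$. By the hypothesis on roots, $h$ is conjugate to $g$ in $G$.
\end{proof}

These theorems carry over to several relatives of the braid groups. We will use the evident fact that conjugacy separability, and tameness of all elements, pass to direct factors.

\begin{coroll%
ary}\label{cor:pure}
The following groups are hereditarily conjugacy separable: the pure mapping class groups of punctured spheres, the pure braid groups $P_n(S^2)$ of the sphere, and the pure monomial braid groups $P(r,1,n)$.
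\end{corollary}

\begin{proof}
For $n\ge2$, the pure mapping class group $\Gamma$ of the sphere with $n+1$ punctures is a direct factor of $P_n\cong\Z\times\Gamma$, and $P_{n+1}(S^2)\cong\Z_2\times\Gamma$, see \cite{Bir75,FM12}. Taking the product with $\Z_2$ preserves tameness of all elements. The remaining groups in these two families are trivial.

The group $P(r,1,n)$ is the fundamental group of the complement in $\C^n$ of the hyperplane arrangement defined by $z_1\cdots z_n\prod_{i<j}(z_i^r-z_j^r)$. Raising the coordinates to the $r$-th power exhibits this space as a finite cover of the space of $n$ distinct ordered points in $\C^*$, whose fundamental group is $P_{n+1}$.
\end{proof}

\begin{corollary}\label{cor:artin}
The Artin groups of types $B_n$, $\widetilde A_{n-1}$, and $\widetilde C_{n-1}$ are conjugacy separable for all $n\ge3$.
\end{corollary}

\begin{proof}
The Artin groups of types $B_n$ and $\widetilde C_{n-1}$ are the subgroups of the braid group on $n+1$ strands that fix one and two of the marked points, respectively. The Artin group $A$ of type $\widetilde A_{n-1}$ consists of the braids in the first of these subgroups whose total linking number with the fixed strand is zero, see \cite{CC05,LL10}. Hence $A\times\langle\Delta_{n+1}^2\rangle$ has finite index in the braid group as well. Lee and Lee \cite{LL10} proved that roots are unique up to conjugacy in all three Artin groups, and so they are in $A\times\Z$. Now apply Theorem~\ref{thm:full}, and pass to the direct factor $A$.
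\end{proof}

Finite quotients also decide whether two closed curves in a punctured disk, not necessarily simple, differ by a braid. Let $B_n$ act on the free group $F_n$ by the Artin representation.

\begin{corollary}\label{cor:curves}
Let $u,v\in F_n$. Suppose that for each characteristic subgroup $N$ of finite index in $F_n$, some braid takes the conjugacy class of $u$ in $F_n/N$ to that of $v$. Then some braid takes the conjugacy class of $u$ in $F_n$ to that of $v$.
\end{corollary}

\begin{proof}
Let $G=F_n\rtimes B_n$. By compactness, $u$ and $v$ are conjugate in $\hat G$. The group $G$ contains $F_n\rtimes P_n\cong P_{n+1}$ with finite index. So some conjugate of $v$ in $G$ is conjugate to $u$ in $\hat P_{n+1}$, and hence in $P_{n+1}$ by Theorem~\ref{thm:pure}. Thus $u$ and $v$ are conjugate in $G$, as required.
\end{proof}

\begin{remark}
By the congruence subgroup property for braid groups, see Asada \cite{Asa01} and McReynolds \cite{McR12}, every finite quotient of $B_n$ factors through the image of $B_n$ in $\Aut(F_n/N)$, for some characteristic subgroup $N$ of finite index. So these images suffice to distinguish the conjugacy classes of $B_n$.
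\end{remark}

\begin{remark}
Our argument has three limits. It does not show that $B_n$ is hereditarily conjugacy separable, since Theorem~\ref{thm:full} gives no control of the profinite centralizers of braids that are not pure. It does not treat surfaces of higher genus, where deleting marked points no longer ends at the trivial group. Finally, it does not show that nilpotent quotients distinguish the conjugacy classes of $P_n$, since Theorem~\ref{thm:HWZ} uses arbitrary finite quotients.
\end{remark}

\end{document}
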